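\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{btheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{question*}{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}

\title{Finitely presented simple groups with prescribed Morse subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated group has solvable word problem if and only if it is a Morse subgroup of a finitely presented simple group. In particular, there are finitely presented simple groups with Morse elements, and hence with cut points in every asymptotic cone, and every hyperbolic group is a stable subgroup of a finitely presented simple group.

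The proof combines graphical small cancellation with a new form of the Higman embedding theorem.
\end{abstract}

\section{Introduction}

A subgroup of a finitely generated group is \textbf{Morse} if quasi--geodesics with endpoints in the subgroup remain close to it. Peripheral subgroups of relatively hyperbolic groups have this property \cite{DS}. Cordes and Hume \cite{CH2} use small cancellation theory to realise any finite collection of finitely generated groups as the peripherals of a one--ended group, and they tell such groups apart using variants of the stable dimension of \cite{CH1}.

Our aim is to realise prescribed Morse subgroups at the opposite algebraic extreme, inside finitely presented simple groups.

The usual sources of Morse elements also supply many quotients. Acylindrically hyperbolic groups contain Morse elements \cite{Sis}, and they are SQ--universal \cite{DGO}. The two phenomena can be separated by imposing infinitely many relations. Olshanskii, Osin and Sapir construct Tarski monsters in which every non-trivial element is Morse \cite{OOS}, and Abbott and Zbinden construct a Morse local-to-global group which has a Morse element and is not acylindrically hyperbolic \cite{AZ}. Dru\c{t}u, Spriano and Zbinden suggest that such questions should be asked for finitely presented groups \cite{DSZ}.

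The familiar finitely presented simple groups have no Morse geodesics at all. The groups of Burger and Mozes \cite{BM} are quasi--isometric to products of trees, and Thompson's groups have linear divergence \cite{GS}.

\begin{question*}
Can a finitely presented simple group contain a Morse element? Which groups are Morse subgroups of finitely presented simple groups?
\end{question*}

Finitely presented simple groups have solvable word problem, and therefore so do their finitely generated subgroups \cite{BH}. We show that this is the only restriction.

\begin{btheorem}\label{A}
Let $H$ be a finitely generated group with solvable word problem. There is a finitely presented simple group $G$, generated by two elements, which contains $H$ as an undistorted Morse subgroup. Moreover, for any non-trivial $g\in G$, every element of $G$ is a product of $36$ conjugates of $g$.
\end{btheorem}

The existence of an embedding into a finitely presented simple group, with no geometric condition, is the Boone--Higman conjecture. It was recently proved by OpenAI \cite{OAI}. We do not use that result, so Theorem \ref{A} includes another proof of it.

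To our knowledge, no finitely presented simple group was previously known to contain a Morse geodesic.

\begin{btheorem}\label{B}
There is a finitely presented simple group which has a Morse element. All its asymptotic cones have cut points, and all its quasimorphisms are bounded.
\end{btheorem}

The hyperbolic part of such a group can have arbitrarily large dimension.

\begin{btheorem}\label{C}
Every hyperbolic group is a stable subgroup of a finitely presented simple group. In particular, the stable dimension of finitely presented simple groups is unbounded.
\end{btheorem}

We also obtain a counterpart of the main result of \cite{CH2}.

\begin{btheorem}\label{D}
Let $\mathcal H$ be a finite collection of finitely generated groups with solvable word problem. There are infinitely many quasi--isometry types of finitely presented simple groups containing each member of $\mathcal H$ as a Morse subgroup.
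\end{btheorem}

The strategy is to impose infinitely many small cancellation relations which force simplicity, and to derive them from finitely many relations using Higman embeddings. Olshanskii and Sapir used machines for a similar purpose in constructing finitely presented torsion-by-cyclic groups \cite{OS}. In a simple group, the generators added by the Higman embeddings must themselves be words in the original generators, and this could cause a collapse.

Two devices prevent it. First, each relation is cut into cells of several colours, and each colour has its own Higman embedding. Second, these embeddings are \textbf{tight}: the part of a diagram which they contribute has size linear in the number of added generators that it uses. The inequality behind tightness (Proposition \ref{sum}) resembles the bound on isolated components in relatively hyperbolic groups \cite{Osin,DGO}, although our subgroups need not be finitely presented. For earlier geometric refinements of Higman's theorem see \cite{BORS,Wag}. Our treatment of diagrams follows graphical small cancellation theory \cite{Oll,Gru}.

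\subsection*{Plan of the paper}
Section \ref{prelim} contains the definitions and quoted results. We construct tight embeddings in Section \ref{tight}. In Section \ref{sc} we define $G$ and prove a linear inequality for its diagrams. Theorems \ref{A}--\ref{D} are proved in Section \ref{main}.

\section{Preliminaries}\label{prelim}

\begin{definition}
A subgroup $H$ of a finitely generated group $G$ is \textbf{Morse} if for each $Q\geq1$ there is $\rho$ such that every $(Q,Q)$--quasi--geodesic with endpoints in $H$ stays within distance $\rho$ of $H$. An element is \textbf{Morse} if it generates an infinite undistorted Morse subgroup.
\end{definition}

It suffices to test edge paths in a Cayley graph. A subgroup is \textbf{stable} exactly when it is hyperbolic, undistorted and Morse \cite{Tran}. The \textbf{stable dimension} of a group is the supremum of the asymptotic dimensions of its stable subsets \cite{CH1}.

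We need two results on algorithms. The first follows from the computable bound on the Dehn function in \cite[Theorem 1.1]{BORS}.

\begin{theorem}[Birget--Olshanskii--Rips--Sapir]\label{bors}
Every finitely generated group with solvable word problem is an undistorted subgroup of a finitely presented group with solvable word problem.
\end{theorem}

Write $\varphi_e$ for the partial function computed by the $e$th program.

\begin{theorem}[Kleene's recursion theorem \cite{Rog}]\label{kleene}
For every partial computable function $\psi$ of two variables there is $e$ such that $\varphi_e=\psi(e,\cdot)$.
\end{theorem}

A \textbf{diagram} is a finite connected graph in the $2$--sphere, with oriented edges labelled by letters, and with one complementary region chosen as the \textbf{outside}. The other regions are \textbf{faces}. Reading around a face gives its label, and reading around the outside gives the boundary word. A finite list of words \textbf{fills} $w$ if $w$ is freely equal to a product of conjugates of these words or their inverses, one for each entry. We always replace entries by their cyclic reductions and discard empty ones.

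By van Kampen's lemma \cite[Chapter V]{LS}, the face labels of a diagram fill its boundary word. Conversely, any filling of $w$ has a sublist which is the list of face labels of a diagram with boundary word $w$. An entry in a filling may be replaced by a filling of that entry.

Deleting an edge labelled $a$ from a diagram has one of the following effects.
\begin{itemize}
\item If it separates two faces, they \textbf{merge}.
\item If it separates a face from the outside, the face is \textbf{absorbed} into the boundary word.
\item If one face lies on both sides, its label is $apa^{-1}q$, where $p$ and $q$ label closed paths. One of these paths bounds a diagram made of some of the other faces. We say that we \textbf{split} the label into $p$ and $q$.
\end{itemize}

\begin{lemma}\label{planar}
\begin{enumerate}
\item A simple planar graph with $n$ vertices has at most $3n$ edges.
\item Read around a face $\Pi$ and, for some of its edges, record the region on the other side, assumed different from $\Pi$. If $q$ different regions are recorded, the sequence consists of at most $2q-1$ runs of equal terms.
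\item If a diagram with $F$ faces has no vertex of degree one, then the degrees of its vertices of degree at least three have sum at most $6F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (3) follow from Euler's formula. For (2), the Jordan curve theorem excludes subsequences $a,b,a,b$ with $a\neq b$. So the stretches between consecutive runs of the first term have no terms in common, and the bound follows by induction.
\end{proof}

In (2) we may regard the outside as cut into one region for each letter of the boundary word.

\section{Tight embeddings}\label{tight}

\begin{definition}
Let $U$ be generated by a finite set $S\sqcup Y$, and let $M=\langle S\rangle$. Write $\|w\|$ for the number of letters of $w$ in $Y^{\pm1}$. A non-empty cyclically reduced word $w$ is \textbf{tight} if it is trivial in $U$ and $|w|\leq30\|w\|$.

The embedding $M\leq U$ is \textbf{tight} if every word $w$ trivial in $U$ has a filling by words in $S$ trivial in $M$, together with tight words $w_1,\dots,w_q$ satisfying $\sum\|w_j\|\leq\|w\|$.
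\end{definition}

We will choose a program by Theorem \ref{kleene}, so we need to embed a whole sequence of groups at once.

\begin{theorem}\label{thm:tight}
Let $(M_e)_{e\in\N}$ be groups generated by a finite alphabet $S$, with uniformly solvable word problem. There are a finite alphabet $Y$ and finitely presented groups $U_e$ generated by $S\sqcup Y$, with uniformly solvable word problem, such that the identity on $S$ induces a tight embedding $M_e\leq U_e$ for every $e$.
\end{theorem}

We begin with a version which has no geometric conclusion.

\begin{lemma}\label{universal}
Let $(L_e)$ be groups generated by a fixed finite alphabet, with uniformly solvable word problem. There is one finitely presented group $V$ with solvable word problem which contains every $L_e$, in such a way that the embeddings are computable and membership in $L_e$ is decidable, uniformly in $e$.
\end{lemma}
\begin{proof}
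Let $L$ be the free product of the $L_e$, with generators $l_1,l_2,\dots$. Put $v_i=\alpha^{-i}\beta\alpha^i$ and form the Higman--Neumann--Neumann extension
\[
L^+=\langle L*F(\alpha,\beta),\,t\mid t^{-1}v_it=l_iv_i\ (i\geq1)\rangle .
\]
It is generated by $\alpha,\beta,t$. Projection to $F(\alpha,\beta)$ is injective on both associated subgroups, which lets us decide membership in them. By Britton's lemma, the word problem of $L^+$ and membership in $L_e$ are decidable. Apply Theorem \ref{bors} to $L^+$. Membership in an undistorted subgroup of a group with solvable word problem is decidable by a finite search.
\end{proof}

\subsection{Filling loops by grids}

Fix $e$ and write $M=M_e$. The constructions below are computable uniformly in $e$.

Let $\Theta_0$ be the Cayley graph of $M$, with each edge labelled $s$ divided into two edges labelled by \textbf{half-letters} $s',s''$. The vertices belonging to $M$ are called \textbf{principal}.

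For each non-empty word $r$ trivial in $M$, reduced or not, take an $n\times n$ square grid with $n=2|r|$. Collapse its left, top and right sides to one point, and attach its bottom side along the loop which reads $r$ from the identity. Orient the remaining edges and label each by its own new \textbf{code letter}. Attach all $M$--translates of these grids, with the same labels, and call the resulting graph $\Theta$. The group $M$ acts freely on $\Theta$, and two edges have the same label exactly when they lie in the same orbit.

The \textbf{type} of a square consists of the parities of its two coordinates and, for squares in the bottom row, the half-letter on its bottom side. The \textbf{class} of a code letter is the pair of types of the two squares containing its edge. There are finitely many types and classes. Each one already occurs infinitely often for the words $ww^{-1}$, so the sets of types and classes do not depend on $e$. Enumerate the letters of class $\kappa$ as $c_{\kappa,i}$, $i\in\Z$.

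Let $\Theta_\tau$ be the union of the boundaries of the squares of type $\tau$, and let $\Theta_\kappa$ be the union of the edges of class $\kappa$. An edge lies in one of these subgraphs if and only if its label occurs there.

\begin{lemma}\label{grid}
\begin{enumerate}
\item A component of $\Theta_\tau$ is the boundary of one square, or a union of such boundaries through a common principal vertex. It has diameter at most $4$ and at most one principal vertex.
\item $\Theta_\kappa$ is a union of disjoint stars.
\item $d_\Theta(1,m)=2|m|_S$ for all $m\in M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Distinct squares of one type can meet only in $\Theta_0$. A square meeting $\Theta_0$ contains exactly one principal vertex. If it also contains a midpoint, then that midpoint and the type determine its bottom edge. Thus distinct squares of one type which meet contain the same principal vertex.

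(2) Every code edge has an endpoint interior to its grid, and the four edges at such a vertex have different classes.

(3) Consider a path in a grid between the bottom vertices in positions $i$ and $i'$. If it avoids the collapsed point, its length is at least $|i-i'|$. Otherwise its length is at least $\min(i,n-i)+\min(i',n-i')$. In either case it can be replaced by a path along the bottom side which is no longer.
\end{proof}

Let $W$ be the group generated by the labels of $\Theta$, whose relators are the labels of closed paths. Let $W_\tau$ and $W_\kappa$ be the subgroups generated by the labels of $\Theta_\tau$ and $\Theta_\kappa$.

\begin{lemma}\label{W}
The map $s\mapsto s's''$ embeds $M$ in $W$. A path in $\Theta$ whose label is trivial in $W$ is closed. The group $W_\kappa$ is free on the $c_{\kappa,i}$. The word problem of $W$, and membership in $W_\tau$ and $W_\kappa$, are decidable.
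\end{lemma}
\begin{proof}
Choose representatives $\bar v$ for the orbits of vertices, including the identity. Put $t_1=1$, and let $F$ be free on symbols $t_{\bar v}$ for the other representatives. Define $\theta(g\bar v)=gt_{\bar v}\in M*F$. Sending the label of an edge from $v$ to $v'$ to $\theta(v)^{-1}\theta(v')$ defines a homomorphism $W\to M*F$. It has an inverse, which sends $m$ and $t_{\bar v}$ to the labels of paths from $1$ to $m$ and to $\bar v$. Since $\theta$ is injective, this proves the first two claims and solves the word problem.

Let $\Xi$ be $\Theta_\tau$ or $\Theta_\kappa$. Consider a product of labels of non-closed paths in $\Xi$, where the end of each path and the start of the next lie in different orbits. Each factor has the form $t_{\bar v}^{-1}gt_{\bar v'}\neq1$. It contains a letter of $F$, because each component of $\Xi$ has at most one principal vertex. None of these letters cancels in the product.

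Every non-empty reduced word in the $c_{\kappa,i}$ is such a product, since $\Theta_\kappa$ is a forest. So $W_\kappa$ is free on these letters. In general, any element of $W_\tau$ or $W_\kappa$ is such a product: use as few paths as possible. Its normal form in $M*F$ bounds the number of paths and lists the orbits of their non-principal endpoints. By Lemma \ref{grid}, each path can be taken to have length at most $4$, and to use only half-letters and code letters from the grids with one of these endpoints in their interior. Membership is therefore decided by a finite search.
\end{proof}

Form the multiple HNN extension
\[
\Gamma=\langle W,\ x_\kappa\mid x_\kappa^{-1}c_{\kappa,i}x_\kappa=c_{\kappa,i+1}\rangle ,
\]
and let $L_\tau\leq\Gamma$ be generated by $W_\tau$ and the $x_\kappa$ with $\tau\in\kappa$. This subgroup is generated by those $x_\kappa$, the corresponding $c_{\kappa,0}$, and at most one half-letter.

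The word problem of $\Gamma$ is solvable by Britton's lemma. Since $W_\kappa\leq W_\tau$ when $\tau\in\kappa$, a Britton--reduced word represents an element of $L_\tau$ exactly when all its stable letters have $\tau\in\kappa$ and all its coefficients lie in $W_\tau$. So membership in $L_\tau$ is decidable.

For each $\tau$, apply Lemma \ref{universal} to the groups $L_\tau$ obtained as $e$ varies, giving a group $V_\tau$. Choose disjoint finite generating sets of the $V_\tau$ and call their elements \textbf{$V$--letters}. Define $U=U_e$ by amalgamating each $V_\tau$ with $\Gamma$ along $L_\tau$. Let $Y$ consist of the half-letters, the $x_\kappa$, the $c_{\kappa,0}$ and the $V$--letters.

The groups $W$, $\Gamma$ and $V_\tau$ embed in $U$, and the normal form theorem for amalgams solves its word problem, uniformly in $e$.

The group $U$ is finitely presented. Take the relations $s=s's''$, finite presentations of the $V_\tau$, and the identifications of the generators of each $L_\tau$ with words in $V_\tau$. Regard $c_{\kappa,i}$ as an abbreviation for $x_\kappa^{-i}c_{\kappa,0}x_\kappa^i$. The boundary of each square is a relation in some $L_\tau$, so it follows from these relations. The squares fill every closed path in $\Theta$, so all the relations of $\Gamma$ follow.

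\subsection{Bounding isolated syllables}

\begin{proposition}\label{sum}
Suppose $m_1y_1\cdots m_ky_k=1$ in $U$, where $m_i\in M$ and $y_i\in Y^{\pm1}$. If the $k$ cosets $m_1y_1\cdots m_{i-1}y_{i-1}M$ are distinct, then $\sum|m_i|_S\leq28k$.
\end{proposition}
\begin{proof}
We allow each non-trivial element $m\in M$ as a letter, and let $\Theta^+$ be $\Theta$ with an extra edge labelled $m$ from $g$ to $gm$ for all $g\in M$. We use the following words.
\begin{itemize}
\item A \textbf{white} word is the label of a closed path in $\Theta^+$.
\item A \textbf{band} is a word $x_\kappa^{-1}\epsilon x_\kappa\epsilon'^{-1}$, where $\epsilon$ is a word in the $c_{\kappa,i}$ and $\epsilon'$ is obtained by increasing each index by one.
\item A \textbf{black} word is either a band, or a word which contains a $V$--letter, is trivial in some $V_\tau$, and uses only generators of $V_\tau$, labels of $\Theta_\tau$ and letters $x_\kappa$ with $\tau\in\kappa$.
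\end{itemize}
By Britton's lemma, a trivial word without $V$--letters has a filling by white words and bands which, in total, contain no more letters $x_\kappa^{\pm1}$ than it does. We use this whenever a modification produces such a word.

Choose a diagram for $m_1y_1\cdots m_ky_k$ with white and black faces. Minimise first the number of $V$--letters in the face labels, then the number of letters $x_\kappa^{\pm1}$ in them, and then the total length of the white labels.

\emph{There are at most $k$ black faces.} Suppose an edge labelled by a generator of $V_\tau$ has a face on each side. If the faces differ, merge them. If they coincide, split the label. Both parts are trivial in $U$, hence in $V_\tau$. Either operation reduces the number of $V$--letters. So every black face which is not a band has a $V$--letter on the boundary of the diagram.

If an $x_\kappa$--edge of a band lies on a different face, that face is a band for $\kappa$ or a black face of some type $\tau\in\kappa$, and we can merge the two. If the band lies on both sides, we can split its label into two trivial words in code letters. Either operation reduces the number of letters $x_\kappa^{\pm1}$. So every black face borders one of the letters $y_j$, which proves the claim.

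\emph{No edge has white faces on both sides.} Two different white faces with a common edge merge into a white face, since edges with the same label are translates. If one white face lies on both sides, the two parts of its label are trivial in $W$, so they are white by Lemma \ref{W}. Either operation reduces the total white length.

Suppose $m_i\neq1$. The edge $m_i$ is not identified with another $m_j$, as the cosets are distinct. It therefore lies on a white face $\Pi_i$. For the same reason, no other $m_j$ lies on $\Pi_i$. The rest of the boundary of $\Pi_i$ thus lifts to a path in $\Theta$ between $1$ and $m_i$, and each of its edges borders a black face or a letter $y_j$.

Let $q_i$ be the number of different black faces and letters $y_j$ which occur. By Lemma \ref{planar}(2), this path is a concatenation of at most $2q_i$ subpaths, each a single edge or contained in some $\Theta_\tau$. Lemma \ref{grid} gives $2|m_i|_S\leq8q_i$.

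There are at most $k$ faces $\Pi_i$ and at most $k$ black faces, so at most $6k$ pairs of them are adjacent, by Lemma \ref{planar}(1). Each $y_j$ borders at most one face. Hence $\sum q_i\leq7k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tight}]
It remains to prove tightness, which we do by induction on $k=\|w\|$. Using relations of $M$ and cyclic reduction, we may assume that $k\geq1$ and that $w=m_1y_1\cdots m_ky_k$ is cyclically reduced, with each $m_i$ a geodesic word in $S$.

If the cosets in Proposition \ref{sum} are distinct, then $|w|\leq29k$ and $w$ is tight. Otherwise a subword $y_im_{i+1}\cdots y_j$, containing between $1$ and $k-1$ letters of $Y^{\pm1}$, represents an element of $M$. Inserting a word for this element and its inverse fills $w$ by two trivial words. Each contains fewer than $k$ letters of $Y^{\pm1}$, and together they contain $k$. Apply the induction hypothesis to both.
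\end{proof}

\section{Small cancellation over tight embeddings}\label{sc}

Fix a group $H$ with solvable word problem and a finite generating alphabet $S_H$. We include a letter representing the identity, so that infinitely many cyclically reduced words are trivial in $H$.

\subsection{Wheels}

Take disjoint two--letter alphabets $B=\{b_1,b_2\}$, $X$, $X'$, $J$ and $K_1,\dots,K_4$. Put
\[
A_1=\{b_1\},\quad A_2=\{b_2\},\quad A_3=X,\quad A_4=X',
\]
\[
S_c=A_c\cup J\cup K_c\quad(1\leq c\leq4),\qquad S_0=K_1\cup\dots\cup K_4 .
\]
We call $0,\dots,4$ \textbf{colours}. No $S_c$ contains $B$, and no $S_c$ meets both $X$ and $X'$.

A \textbf{marker} in an ordered alphabet $\{x,y\}$ is a word $xy^ax$ with $a\geq1$. A \textbf{code word of size $n$} is a product of $n$ markers with consecutive exponents. Whenever we choose a code word, we use the smallest exponents not yet used in its alphabet. The only markers occurring as subwords of a product of markers are its factors. Each marker of a code word of size $n$ takes up at most $2/n$ of its length.

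Choose an infinite sequence of code words of size $100$ in $B$. Assign the first few as \textbf{names} $\omega_y$ to the letters $y\notin B$ introduced so far, including those of $S_H$. The others are reserved for letters introduced later.

Let $\sigma_1\cdots\sigma_p$ be a cyclically reduced word in which each \textbf{segment} $\sigma_i$ is a letter of $B^{\pm1}$ or a code word in $X$ or $X'$. Let $c(i)$ be the colour for which $\sigma_i$ is a word in $A_{c(i)}$. A \textbf{wheel} on this word is a labelled planar graph made of:
\begin{itemize}
\item a cycle labelled $\sigma_1\cdots\sigma_p$, called the \textbf{rim};
\item a cycle labelled $k_1\cdots k_p$, called the \textbf{hub}, whose \textbf{hub arcs} $k_i$ are new code words in $K_{c(i)}$;
\item \textbf{spokes} from the start of $k_i$ to the start of $\sigma_i$, labelled by new code words $j_i$ in $J$.
\end{itemize}
Its \textbf{cells} are $j_i\sigma_ij_{i+1}^{-1}k_i^{-1}$, of colour $c(i)$, and the hub, of colour $0$. A cell of colour $c$ is a word in $S_c$. Together the cells fill the rim.

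A \textbf{request} is one of the following.
\begin{enumerate}
\item A non-empty cyclically reduced word $r$ in $S_H$. It has one wheel, whose rim is obtained by replacing the letters of $r$ by their names and reducing cyclically.
\item A pair $(u,w)$ of reduced words in $B$, with $u$ non-empty. It has two wheels, with rims
\begin{equation}\label{rims}
Z_1uZ_2u\cdots Z_{36}u\qquad\text{and}\qquad Z_1Z_2\cdots Z_{36}w .
\end{equation}
Each \textbf{block} $Z_s$ is a new code word in $X$ followed by a new code word in $X'$. The two rims use the same blocks.
\end{enumerate}
Every rim has segments of at least two colours. In the first case this holds because cancellation between names removes no complete marker. Simple cycles in wheels have cyclically reduced labels. A marker in an alphabet other than $B$ occurs at most once in each wheel. It occurs in two wheels only if it belongs to a block.

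Each program $e$ determines a sequence of requests $\varphi_e(1),\varphi_e(2),\dots$, which stops if a value is undefined or is not a request. We build their wheels in order. Let $t_i\geq1$ be the time needed to compute the first $i$ requests, and let $p_i$ be the total number of cells for request $i$. Let $D_i$ be $100$ plus the total length of the wheels for the first $i$ requests. For request $i$, put
\begin{equation}\label{sizes}
n_i=t_i\,p_i\,D_{i-1}^4 ,
\end{equation}
and choose the sizes as follows.
\begin{itemize}
\item The code words in the blocks have size $2n_i$.
\item The spokes have size $N_i$, defined as $n_i$ times the total length of the rims.
\item The hub arcs have size $100$ times the total length of the rims and spokes.
\end{itemize}

Let $M_{c,e}$ be the group generated by $S_c$ whose relators are the cells of colour $c$. A piece in this presentation contains no complete marker of a hub arc, so the choice of sizes gives the condition $C'(1/6)$. Cells of length at most $n$ come from requests found within $n$ steps. Dehn's algorithm \cite[Chapter V]{LS} therefore solves the word problem in $M_{c,e}$ uniformly in $e$, whether or not the program halts.

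Theorem \ref{thm:tight} gives tight embeddings $M_{c,e}\leq U_{c,e}$, where $U_{c,e}$ is generated by $S_c\sqcup Y_c$. We take the $Y_c$ disjoint from one another and from all previous alphabets, and call their letters \textbf{private}. They do not depend on $e$. Give them names from the reserved sequence, and let $P_0$ be the largest length of a word $y^{-1}\omega_y$.

From now on diagrams have four kinds of faces:
\begin{itemize}
\item \textbf{naming faces}, labelled $y^{-1}\omega_y$;
\item \textbf{$H$--faces}, labelled by words in $S_H$ trivial in $H$;
\item \textbf{tight faces}, labelled by tight words for some $U_{c,e}$;
\item \textbf{wheel faces}, labelled by simple cycles in wheels, excluding the rims of requests of the first kind.
\end{itemize}
A wheel face is a \textbf{rim face} if it is one of the words \eqref{rims}, and an \textbf{inner face} otherwise. Every inner face contains a hub arc.

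\subsection{The group $G$}

Fix a computable list, without repetition, of all requests of the second kind and all requests of the first kind which are trivial in $H$.

Define $\psi(e,i)$ as follows. Compute the first $i-1$ requests of $e$ and their wheels. Go through the list, starting just after request $i-1$, or at the beginning if $i=1$. Return the first entry which is either of the first kind, or is a pair $(u,w)$ for which the following search fails:
\begin{quote}
Look for a diagram with boundary word $u$, whose wheel faces belong to the first $i-1$ requests, and whose faces have total perimeter at most $(P_0+60+D_{i-1})|u|$.
\end{quote}
This is a finite search, because the word problems of $H$ and $U_{c,e}$ are solvable. By Theorem \ref{kleene}, choose $e$ with $\varphi_e=\psi(e,\cdot)$. By induction on $i$, this program makes an infinite sequence of requests. We fix this $e$ and drop it from the notation.

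\begin{definition}
The group $G$ is generated by all the letters above. Its relators are those of finite presentations of $U_0,\dots,U_4$, together with the words $y^{-1}\omega_y$.
\end{definition}

Thus $G$ is finitely presented and generated by $B$. We use the word metric given by all its letters.

Every cell is a relation in some $M_c$, so every closed path in a wheel has trivial label in $G$. All cyclically reduced relations of $H$ are requested, so they hold in $G$ too. Hence all face labels are trivial in $G$. Conversely, by tightness, every word trivial in $G$ has a filling by face labels. The rim of a request of the first kind is filled by naming faces and one $H$--face.

\subsection{Minimal diagrams}

The \textbf{complexity} of a filling is the following sequence of numbers, ordered lexicographically:
\begin{enumerate}
\item the number $\pi$ of private letters in tight faces;
\item the number of letters from $J\cup S_0$ in wheel faces;
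\item the number of letters from $X\cup X'$ in wheel faces;
\item the number $\nu$ of naming faces;
\item the total length $\eta$ of the $H$--faces.
\end{enumerate}
Letters are counted with either sign. A proper sublist has smaller complexity.

A \textbf{framed word} is a word with some disjoint distinguished subwords. At most one of these, the \textbf{$U$--side}, is a word in $S_c\cup Y_c$ for some $c$. The others, the \textbf{$H$--sides}, are words in $S_H$. The remaining letters are \textbf{ordinary}, and we write $\ell$ for their number.

Framed words are \textbf{equivalent} if they differ by replacing sides with words equal to them in $U_c$ or in $H$, respectively. A diagram is \textbf{minimal} if its complexity is least among all fillings of framed words equivalent to its boundary word. Every framed word trivial in $G$ is equivalent to the boundary word of a minimal diagram.

Call a word \textbf{forbidden} if it is one of the following:
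\begin{itemize}
\item a word in $S_c\cup Y_c$ which is non-trivial in $U_c$;
\item a word in $S_H$ which is non-trivial in $H$;
\item a word $u$ for which some pair $(u,w)$ is requested.
\end{itemize}
We will prove that no forbidden word is trivial in $G$. Until then we work with diagrams $\Delta$ satisfying
\begin{equation}\tag{$*$}
\text{no forbidden word has a filling of smaller complexity than }\Delta .
\end{equation}
Two faces \textbf{share} a marker if a path with that label is a subpath of both their boundaries.

\begin{lemma}\label{reduced}
Let $\Delta$ be a minimal diagram satisfying $(*)$.
\begin{enumerate}
\item Each private edge of a tight face, and each edge of an $H$--face, borders a naming face or an ordinary letter. Hence $\pi+\eta\leq\nu+\ell$.
\item No two naming faces share a marker. No two faces of the same wheel share a marker in an alphabet other than $B$.
\item Every inner face contains a spoke or hub arc with no edge on the $U$--side.
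\item For each request, at least half of its rim faces contain a block none of whose markers is shared with another rim face.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Consider a private edge of a tight face $\Pi$ of colour $c$. If it lies on the $U$--side, absorb $\Pi$. If it lies on a different tight face, that face has colour $c$, and we merge the two. If $\Pi$ lies on both sides, split its label. One part bounds a diagram of smaller complexity, so it is trivial in $U_c$ by $(*)$, and hence so is the other part.

In the last two cases, tightness refills the resulting words by cells and tight faces, using fewer private letters than before. All three operations decrease $\pi$, contradicting minimality.

The same argument for $H$--faces decreases $\eta$ and does not increase the other entries. The inequality follows because a naming face has only one letter outside $B^{\pm1}$.

(2) Two naming faces sharing a marker merge into a freely trivial word, so both can be removed.

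Two faces of one wheel sharing a marker as stated merge into a closed path in that wheel, since the marker occurs there only once. Fill this path by simple cycles, using no edge more often than the path does. If the rim of a request of the first kind appears, fill it by naming faces and an $H$--face. This either decreases the second entry of the complexity, or decreases the third without increasing the second. The first is unchanged.

(3) Suppose that every spoke and hub arc of an inner face $\Pi$ has an edge on the $U$--side, which has colour $c$. If $c=0$, then $\Pi$ has no spokes. So it is a hub, which is a relation in $U_0$, and we absorb it.

If $c\neq0$, then all hub arcs of $\Pi$ are words in $K_c$. They do not form the whole hub, as the rim has at least two colours. So $\Pi$ contains a subpath $j_i^{-1}k_i\cdots k_{i'}j_{i'+1}$, up to orientation. Cut $\Pi$ along a new path labelled $\sigma_i\cdots\sigma_{i'}$. One part has a label in $S_c$ which is trivial in $M_c$. It borders the $U$--side, and we absorb it. The other part is a closed path in the wheel with fewer spokes, which we fill as in (2).

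In both cases the second entry decreases and the first is unchanged.

(4) Fix a request $(u,w)$. Suppose every block of one of its rim faces $\Pi$ has a marker shared with a rim face. Choose such a marker in each block $Z_s$, shared with $\Pi_s$. By (2), $\Pi_s$ belongs to the other wheel of the request.

Suppose $\Pi_s=\Pi_{s+1}$. The two chosen markers are joined along one face by a path labelled $\alpha u\beta$, and along the other by a path labelled $\alpha\beta$. Deleting the interiors of the two markers disconnects the graph. These two paths bound one of the components, with boundary label freely equal to $\alpha u\alpha^{-1}$. The word $u$ is forbidden, so by $(*)$ this component must contain the outside. For a given neighbour of $\Pi$, different values of $s$ give disjoint components. So each neighbour occurs as $\Pi_s=\Pi_{s+1}$ for at most one $s$.

If there are $q$ different faces among the $\Pi_s$, Lemma \ref{planar}(2) now gives $36\leq(2q-1)+q$, so $q\geq13$. By Lemma \ref{planar}(1), fewer than half of the rim faces of the request have this many neighbours among them.
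\end{proof}

Give each naming face weight $100$, each rim face of request $i$ weight $n_i$, and each inner face of request $i$ weight $N_i$. Let $T$ be the total weight of these faces.

\begin{proposition}\label{linear}
If $\Delta$ is minimal and satisfies $(*)$, then $T\leq100\ell$. Consequently $\nu\leq\ell$, there are at most $\ell$ wheel faces, and the faces which are not wheel faces have total perimeter at most $(P_0+60)\ell$.
\end{proposition}
\begin{proof}
We select markers on the boundaries of faces.
\begin{itemize}
\item On a naming face, select all $100$ markers.
\item On an inner face, select $N_i$ markers of a spoke or hub arc given by Lemma \ref{reduced}(3).
\item On each rim face given by Lemma \ref{reduced}(4), select the $2n_i$ markers of one code word in the unshared block. Choose the code word whose alphabet is not used by the $U$--side.
\end{itemize}
At least $T$ markers are selected, and none lies entirely along the sides of the boundary word.

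Repeatedly remove vertices of degree one with their edges. Face labels are cyclically reduced, so this only removes edges which have the outside on both sides. If there are $f$ wheel faces, then Lemma \ref{reduced}(1) shows that there are at most $f+2\nu+\ell$ faces in all. By Lemma \ref{planar}(3), at most $6(f+2\nu+\ell)$ selected markers have an interior vertex of degree at least three.

Any other selected marker $\mu$ has a single region along its other side. That region is not an $H$--face, as the alphabets differ. We count the remaining possibilities, noting that each side of an edge is opposite at most one selected marker.
\begin{itemize}
\item If the region is the outside, then $\mu$ borders an ordinary letter. This accounts for at most $\ell$ markers.
\item Tight faces account for at most $30\pi\leq30(\nu+\ell)$ markers.
\item Otherwise $\mu$ is shared with a naming face or a wheel face. That face differs from the one on which $\mu$ was selected, where $\mu$ occurs only once.
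\end{itemize}
In the last case, if $\mu$ is a word in $B$, then by Lemma \ref{reduced}(2) it lies along the rim part of a wheel face. If $\mu$ is not a word in $B$, then the other face belongs to a different wheel, so $\mu$ lies in a block. By our selection, the other face is then an inner face.

So in the last case $\mu$ is opposite a rim edge of an inner face, or a $B$--edge of a rim face. Write $a(\Pi)$ for the number of such edges of a wheel face $\Pi$. It is at most the length of the rim for an inner face, and at most $p_i$ for a rim face of request $i$. By the choice of sizes, $6+a(\Pi)$ is at most half the weight of $\Pi$. Therefore
\[
T\leq42\nu+37\ell+\sum_{\text{wheel faces }\Pi}\bigl(6+a(\Pi)\bigr)\leq37\ell+\tfrac12T .
\]
This proves the first claim. The others follow because all weights are at least $100$ and $\pi+\eta\leq\nu+\ell$.
\end{proof}

\begin{proposition}\label{forbidden}
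No forbidden word is trivial in $G$. In particular, $H$ and the groups $U_c$ embed in $G$, and Lemma \ref{reduced} and Proposition \ref{linear} hold for all minimal diagrams.
\end{proposition}
\begin{proof}
Suppose otherwise, and take a diagram $\Delta$ of least complexity among all diagrams for forbidden words. It satisfies $(*)$.

If its boundary word is of the first or second forbidden kind, frame the whole word as a single side. Equivalent words are also forbidden, so $\Delta$ is minimal. As $\ell=0$, Proposition \ref{linear} shows that $\Delta$ has no faces. Its boundary word is then freely trivial, a contradiction.

Otherwise the boundary word is $u$, where request $i$ is $(u,w)$. Regard every letter as ordinary. Then $T\leq100|u|<n_i$. The sequence $(n_j)$ is increasing, so all wheel faces of $\Delta$ belong to requests before the $i$th. The total perimeter of its faces is therefore at most $(P_0+60+D_{i-1})|u|$. The search in the definition of $\psi(e,i)$ would have found $\Delta$, so $(u,w)$ would not have been requested.
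\end{proof}

\section{Main Theorems}\label{main}

We first show that $H$ has small coarse intersections with the cosets containing the large faces.

\begin{lemma}\label{cosets}
The subgroup $H$ is undistorted in $G$. Moreover, if $z,z'$ lie in one left coset of some $U_c$, or in one left coset of $H$ other than $H$ itself, and both are within distance $r$ of $H$, then $d(z,z')\leq6r$.
\end{lemma}
\begin{proof}
Consider an $H$--side of a minimal diagram, representing $h\in H$, which has no edge in common with another $H$--side. If one of its edges is traversed twice by this side, the subword between the two traversals is trivial in $G$, hence in $H$. Such subwords may be deleted along with that edge. By Lemma \ref{reduced}(1), every remaining edge borders a naming face or an ordinary letter. Thus
\[
|h|_{S_H}\leq\nu+\ell\leq2\ell .
\]
Applying this to a word for $h$ followed by a geodesic word for $h^{-1}$ proves the first claim.

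For the second, joining $z,z'$ to $H$ gives a relation $hg_1vg_2=1$. Here $g_1,g_2$ are words of length at most $r$, and $v$ lies in $U_c$ or $H$. Frame $h$ and $v$ as sides, so that $\ell\leq2r$. If $v$ is an $H$--side, then $g_1\notin H$, so the two sides cannot have a common edge. Hence $|h|_{S_H}\leq4r$, and $d(z,z')\leq6r$.
\end{proof}

\begin{proposition}\label{morse}
The subgroup $H$ is Morse in $G$.
\end{proposition}
\begin{proof}
Put $r_i=D_i^3$, so that $r_{i+1}\geq2r_i$. Fix $i_0$ with $r_{i_0}\geq P_0$. Given $N\geq1$, put $\rho=2r_{i_0+N}$.

Let $\gamma$ be a path of length $\ell$ which starts in $H$, follows a geodesic to distance $\rho$ from $H$, then stays at distance at least $\rho$ from $H$, and finally returns to $H$ by a geodesic of length $\rho$. Let $d$ be the distance between its endpoints. We claim that
\begin{equation}\label{goal}
N(d-2\rho)\leq\Lambda\ell,\qquad\text{where }\Lambda=26(P_0+60)+100 .
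\end{equation}

Close $\gamma$ by an $H$--side and take a minimal diagram. Subdivide each wheel face into the cells which it encloses in its wheel. The vertices of the diagram map to $G$, and we call their distance from $H$ their \textbf{level}. Say that an edge \textbf{crosses} $r$ if its endpoints have levels $r$ and $r+1$.

Fix $r$ with $P_0\leq r<\rho$. Exactly two letters of the boundary word cross $r$. Each face has an even number of edges crossing $r$, counted with multiplicity. So in the dual graph, these two letters are joined by a chain of distinct faces, with consecutive faces meeting in an edge which crosses $r$.

In a face of the chain with perimeter $P$, two vertices of level $r$ are at distance at most $\min(P,6r)$ in $G$. For a naming face this holds because $P\leq P_0$. Every other face lies in a coset of some $U_c$ or of $H$, and contains a vertex outside $H$, so Lemma \ref{cosets} applies. Following the chain gives
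\[
d\leq2r+\sum_{\Pi\text{ with an edge crossing }r}\min\bigl(|\partial\Pi|,6r\bigr).
\]
A face of perimeter $P$ has edges crossing at most $P$ values of $r$. Averaging over $r_i\leq r<2r_i$, for $i_0<i\leq i_0+N$, we obtain
\begin{equation}\label{average}
d-2\rho\leq\sum_\Pi\min\left(\frac{|\partial\Pi|^2}{r_i},\,12r_i\right).
\end{equation}
We sum this over the $N$ values of $i$.

A face of perimeter $P$ contributes in total at most
\[
\sum_{r_i\leq P}12r_i+\sum_{r_i>P}\frac{P^2}{r_i}\leq26P .
\]
By Proposition \ref{linear}, the faces other than cells therefore contribute at most $26(P_0+60)\ell$.

For the cells we use \eqref{sizes}. A wheel face of request $j$ is divided into at most $p_j$ cells, and has weight at least $p_jD_{j-1}^4$. Fix $i$. There are at most $T$ cells from requests $j\leq i$, and each contributes at most $D_i^2/r_i=1/D_i$ to \eqref{average}. There are at most $T/D_i^4$ cells from requests $j>i$, and each contributes at most $12D_i^3$. Summing over $i$, the cells contribute at most $13T\sum_iD_i^{-1}\leq T\leq100\ell$. This proves \eqref{goal}.

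Now take a $(Q,Q)$--quasi--geodesic edge path with endpoints in $H$, and choose $N\geq2\Lambda Q$. Consider a subpath of length $\ell_0$ whose endpoints are at distance $\rho$ from $H$ and whose other vertices are further away. Extend it to a path $\gamma$ as above. Then $\ell=\ell_0+2\rho$ and $d\geq\ell_0/Q-Q-2\rho$, so \eqref{goal} gives
\[
\frac{\ell_0}{Q}-Q-4\rho\leq\frac{\ell_0+2\rho}{2Q}.
\]
This bounds $\ell_0$ in terms of $Q$, and hence bounds the distance of the quasi--geodesic from $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The group $G$ is finitely presented and generated by $B$. It is non-trivial because it contains $U_0$. By Proposition \ref{forbidden}, Lemma \ref{cosets} and Proposition \ref{morse}, it contains $H$ as an undistorted Morse subgroup.

Let $u,w$ be reduced words in $B$ with $u\neq1$ in $G$. No diagram has boundary word $u$, so the pair $(u,w)$ is requested, and both words \eqref{rims} are trivial in $G$. Writing $z_s=Z_1\cdots Z_s$, we obtain
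\[
w=z_{36}^{-1}=\prod_{s=1}^{36}z_suz_s^{-1}.
\]
Thus every element is a product of $36$ conjugates of $u$, and $G$ is simple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply Theorem \ref{A} to $H=\Z$. A Morse quasi--geodesic gives cut points in all asymptotic cones \cite{DMS}. A quasimorphism is bounded on each conjugacy class, and therefore on the product of $36$ copies of a conjugacy class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Hyperbolic groups have solvable word problem, so Theorem \ref{A} embeds them as stable subgroups. The hyperbolic Coxeter groups of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} have unbounded asymptotic dimension; see also \cite[Section 5]{CH2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
For a decidable set $I\subseteq\N$, the amalgam of free groups
\[
E_I=\langle a,b,c,d\mid a^{-i}ba^i=c^{-i}dc^i\ (i\in I)\rangle
\]
has solvable word problem, and the $i$th relation holds exactly when $i\in I$. Let $H_I$ be the free product of $E_I$ and the members of $\mathcal H$, and let $G_I$ be given by Theorem \ref{A}.

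Each member of $\mathcal H$ is a free factor of $H_I$, so it is Morse in $H_I$. It is also Morse in $G_I$: a quasi--geodesic with endpoints in $H_I$ lies near $H_I$, and moving its vertices to nearest points gives a quasi--geodesic of $H_I$.

Each $G_I$ has computable Dehn function. If the $G_I$ had only finitely many quasi--isometry types, one computable function would bound all these Dehn functions, up to the usual equivalence. There would then be a computable function $f$ such that every decidable set $I$ could be decided in time $O(f)$. This contradicts the time hierarchy theorem.
\end{proof}

\begin{thebibliography}{BORS}
\bibitem[AZ]{AZ} C. Abbott and S. Zbinden, \emph{Connections between the topology of the Morse boundary, the Morse local-to-global property and acylindrical hyperbolicity}, arXiv:2605.11126.
\bibitem[BORS]{BORS} J.-C. Birget, A. Yu. Olshanskii, E. Rips and M. V. Sapir, \emph{Isoperimetric functions of groups and computational complexity of the word problem}, Ann. of Math. 156 (2002).
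\bibitem[BH]{BH} W. W. Boone and G. Higman, \emph{An algebraic characterization of groups with soluble word problem}, J. Austral. Math. Soc. 18 (1974).
\bibitem[BM]{BM} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000).
\bibitem[CH1]{CH1} M. Cordes and D. Hume, \emph{Stability and the Morse boundary}, arXiv:1606.00129.
\bibitem[CH2]{CH2} M. Cordes and D. Hume, \emph{Relatively hyperbolic groups with fixed peripherals}, arXiv preprint, September 2016.
\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).
\bibitem[DMS]{DMS} C. Dru\c{t}u, S. Mozes and M. Sapir, \emph{Divergence in lattices in semisimple Lie groups and graphs of groups}, Trans. Amer. Math. Soc. 362 (2010).
\bibitem[DS]{DS} C. Dru\c{t}u and M. Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, Topology 44 (2005).
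\bibitem[DSZ]{DSZ} C. Dru\c{t}u, D. Spriano and S. Zbinden, \emph{Weak Morse properties in spaces with bounded combings}, arXiv:2503.21325.
\bibitem[GS]{GS} G. Golan and M. Sapir, \emph{Divergence functions of Thompson groups}, Geom. Dedicata 201 (2019).
\bibitem[Gru]{Gru} D. Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem[JS]{JS} T. Januszkiewicz and J. \'Swi\k{a}tkowski, \emph{Hyperbolic Coxeter groups of large dimension}, Comment. Math. Helv. 78 (2003).
\bibitem[LS]{LS} R. Lyndon and P. Schupp, \emph{Combinatorial group theory}, Springer, 1977.
\bibitem[Oll]{Oll} Y. Ollivier, \emph{On a small cancellation theorem of Gromov}, Bull. Belg. Math. Soc. Simon Stevin 13 (2006).
\bibitem[OOS]{OOS} A. Yu. Olshanskii, D. Osin and M. Sapir, \emph{Lacunary hyperbolic groups}, Geom. Topol. 13 (2009).
\bibitem[OS]{OS} A. Yu. Olshanskii and M. Sapir, \emph{Non-amenable finitely presented torsion-by-cyclic groups}, Publ. Math. IH\'ES 96 (2002).
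\bibitem[OAI]{OAI} OpenAI, \emph{Finite algebraic envelopes and the Boone--Higman conjecture}, preprint, September 2026, github.com/openai/math.
\bibitem[Osi]{Osin} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).
\bibitem[Rog]{Rog} H. Rogers, \emph{Theory of recursive functions and effective computability}, McGraw--Hill, 1967.
\bibitem[Sis]{Sis} A. Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. 283 (2016).
\bibitem[Tra]{Tran} H. C. Tran, \emph{On strongly quasiconvex subgroups}, Geom. Topol. 23 (2019).
\bibitem[Wag]{Wag} F. Wagner, \emph{Malnormal subgroups of finitely presented groups}, arXiv:2404.00841.
\end{thebibliography}

\end{document}
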